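# Exact Controllability of the Multidimensional Compressible Euler Equations From an Arbitrarily Small Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full compressible Euler equations of a polytropic gas on the torus of dimension $d\ge 2$, with a control supported in an arbitrary nonempty open set. We prove that every state close to a subsonic constant state can be steered exactly, along a classical solution, to every state close to any other such constant state. This includes gas at rest, where the linearized system is not controllable, and no geometric control condition is assumed. Almost every supersonic constant state is covered as well. The control sets the gas in slow motion and then makes it so heavy that the motion is hypersonic. In that regime an exponentially weighted norm of the logarithmic state decays, and an event-triggered control with positive dwell time removes the perturbation in finite time. Exact boundary controllability in any bounded Lipschitz domain follows.

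## 1. Introduction

Exact controllability of inviscid fluids is well understood in two settings. In one space dimension, classical solutions are treated in [19], flows that cross the sonic speed in [14], and entropy solutions in [12,13]. Recent global stabilization results in that setting can be found in [2]. For incompressible fluids, Coron [4] and Glass [11] proved controllability in two and three dimensions by the return method (see also [6]). A compressible gas in dimension $d\ge2$ presents two obstacles at once.

- Entropy and vorticity move with the gas. In the linearization at rest they do not move at all.
- Sound travels along rays. Exact control of the wave equation essentially requires every ray to meet the control region [1,3], which fails for a small ball in a torus.

The closest earlier work is that of Coron, Glass and Wang [7], who overcome the first obstacle in one dimension. In several dimensions, quasilinear wave equations are exactly controllable under geometric conditions [25,26], but they describe only irrotational isentropic flow. Nersisyan [22] proved approximate controllability of the three-dimensional compressible Euler system with a finite-dimensional force acting on the whole torus. Viscous compressible flow is treated in [10], and boundary stabilization of multidimensional hyperbolic systems in [15,23,24]. We know of no exact controllability theorem for the rotational compressible Euler equations with localized controls when $d\ge2$.

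Our starting point is the design of Diagne and Karafyllis [9] for a production line whose speed decreases with its load. They measure the state by $\sup_x e^{-\sigma x}|\ln(\rho/\rho_s)|$. Transport makes this quantity decay at a rate equal to $\sigma$ times the speed, provided an event-trigger limits what enters at the inlet. Exponential weights of this kind go back to [5] and appear in several dimensions in [15,24].

We carry this mechanism over to gas dynamics. The coordinate $x$ is replaced by a function that increases along every characteristic direction outside a small ball, which plays the role of the inlet. Such a function exists when the gas moves in an irrational direction at high Mach number. In the frame of the gas, the ball is then a fast-moving control region, as in [18]. The main task is to reach this regime from rest without forming a shock. We lower the sound speed by loading the torus with heavy gas, and show that this amplifies errors only by a power of the initial Mach number. We then start the gas from rest with an error smaller than any such power. The outcome is Theorem 4.

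Sections 2 and 3 introduce the model and its solutions. Section 4 constructs the controls, Section 5 gives consequences and limitations, and Section 6 concludes. Two auxiliary lemmas are proved in the Appendix.

**Notation.**

- $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with $d\ge2$, and $\|\cdot\|_j$ is the norm of $H^j(\mathbb T^d)$. We fix integers $k>d/2+1$ and $\ell\ge\max(k,d+2)$.
- $D=\partial_t+u\cdot\nabla$ and $(\operatorname{curl}m)_{il}=\partial_im_l-\partial_lm_i$.
- A vector $\nu$ is *non-resonant* if $\nu\cdot n\ne0$ for all $n\in\mathbb Z^d\setminus\{0\}$. Almost every vector is non-resonant.
- $\beta$ is a smooth nondecreasing function equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$.

## 2. Model of a Polytropic Gas With Localized Control

For $\gamma>1$, the density $\rho>0$, velocity $u$ and pressure $p>0$ satisfy
$$D\rho+\rho\operatorname{div}u=0,\qquad \rho Du+\nabla p=0,\qquad Dp+\gamma p\operatorname{div}u=0. \tag{1}$$
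As in [9], logarithms remove the positivity constraints. Set
$$q=\frac1\gamma\ln p,\qquad S=\ln\frac{\gamma p^{1/\gamma}}{\rho},\qquad c^2=\frac{\gamma p}{\rho}=e^{(\gamma-1)q+S},$$
so that $c$ is the sound speed. The state is $U=(q,u,S)\in H^k$, and the control system is
$$Dq+\operatorname{div}u=f_1,\qquad Du+c^2\nabla q=f_2,\qquad DS=f_3. \tag{2}$$
The control $f=(f_1,f_2,f_3)$ is supported in a given nonempty open set $O\subset\mathbb T^d$. It represents sources of mass, momentum and energy in $O$. A constant state $\bar U$ is *subsonic* if $|\bar u|<\bar c$.

Fix concentric open balls $B_i$ of radii $iR$, $i=1,\dots,4$, with $4R<1/2$ and $\overline{B_4}\subset O$. Fix a smooth function $\chi_0$ that is positive on $B_1$, vanishes elsewhere, and has integral one. Fix also $\chi\in C_c^\infty(B_4;[0,1])$ with $\chi=1$ on $B_3$.

## 3. Notion of Solution

A *trajectory* is a function $U\in C([0,T];H^k)$, piecewise $C^1$ with values in $H^{k-1}$, that solves (2) with $f$ supported in a compact subset of $O$. It is *free* if $f=0$. We write $U_0\to U_1$ if a trajectory joins $U_0$ to $U_1$.

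Trajectories are $C^1$ in space, so they contain no shocks. By the $L^2$ energy estimate, they are determined by $U(0)$ and $f$. System (2) is symmetrized by $\operatorname{diag}(1,c^{-2}I,1)$, so the following classical result applies.

**Theorem 1** ([16], [20, Chapter 2]). *Let $f$ be smooth and $U_0\in H^k$.*

1. *System (2) has a unique maximal solution, continuous in $H^k$ and $C^1$ in $H^{k-1}$. It exists as long as its $H^k$ norm stays bounded, and it is smooth if $U_0$ is smooth.*
2. *If it exists on $[0,T]$, so do the solutions with nearby initial data, and they depend continuously on the data in $C([0,T];H^k)$.*
3. *Let $f=0$, let $\bar U$ be constant and let $T>0$. If $\|U_0-\bar U\|_k$ is small, then $\|U(t)-\bar U\|_k\le C\|U_0-\bar U\|_k$ on $[0,T]$.*

We use two symmetries. For $\alpha\in\mathbb R$ and $\lambda>0$, the map
$$(q,u,S)\mapsto\big(q+\alpha,\ \lambda u,\ S+2\ln\lambda-(\gamma-1)\alpha\big), \tag{3}$$
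combined with a rescaling of time, takes trajectories to trajectories and multiplies $c$ by $\lambda$. Also, with $U^\dagger=(q,-u,S)$, time reversal gives
$$U_0\to U_1\iff U_1^\dagger\to U_0^\dagger. \tag{4}$$

## 4. Event-Triggered and Open-Loop Control Design

### 4.1 Event-Triggered Control at High Mach Number

Fix a non-resonant unit vector $\nu$. The function $3(1-\chi_0)$ has zero mean, so some trigonometric polynomial of zero mean is within distance $1$ of it in the sup norm. By non-resonance, that polynomial equals $\nu\cdot\nabla\varphi$ for a trigonometric polynomial $\varphi$. Hence
$$\nu\cdot\nabla\varphi\ge2\quad\text{outside }B_1. \tag{5}$$
Set $c_*=(2+2\|\nabla\varphi\|_\infty)^{-1}$. Let $\mathcal F_\nu$ be the set of constant states with $\bar u=\lambda\nu$ and $\bar c\le c_*\lambda$ for some $\lambda>0$. This set is connected and invariant under (3). For $-\nu$ we use $-\varphi$, so that $\mathcal F_{-\nu}=\mathcal F_\nu^\dagger$.

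Given $\bar U\in\mathcal F_\nu$, let $\tau=R/(2\lambda)$ and $t_0=0$. At the event time $t_i$, let $\tilde U_i$ be the free solution starting from $U(t_i)$, and apply the control that produces
$$U(t)=\bar U+\Big(1-\beta\big(\tfrac{t-t_i}{\tau}\big)\chi\Big)\big(\tilde U_i(t)-\bar U\big),\qquad t_i\le t\le t_i+\tau. \tag{6}$$
This control is supported in $\operatorname{supp}\chi$. It is then switched off until the next event,
$$t_{i+1}=\inf\{t>t_i+\tau:\ U(t)\ne\bar U\text{ somewhere in }B_2\}, \tag{7}$$
with $\inf\emptyset=\infty$.

**Theorem 2.** *Let $\bar U\in\mathcal F_\nu$ and $T_*=\tau+(1+\max\varphi-\min\varphi)/\lambda$. There are $r,C>0$ such that, if $\|U_0-\bar U\|_k<r$, the rule (6), (7) defines a trajectory with*
$$t_{i+1}-t_i\ge2\tau,\qquad \|U(t)-\bar U\|_k\le C\|U_0-\bar U\|_k,\qquad U(t)=\bar U\ \text{ for }t\ge T_*.$$

**Proof of Theorem 2.** Each cycle lasts at least $\tau$, so a bounded number of free solutions is used before time $T_*+\tau$. By Theorem 1 and the boundedness of multiplication by $\chi$ on $H^k$, they all exist and obey the stated $H^k$ bound if $r$ is small. Decreasing $r$, we may assume that all of them, and $U$, satisfy
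$$|u-\lambda\nu|+c\le2c_*\lambda,\qquad \bar c/2\le c\le2\bar c. \tag{8}$$

For one of these free solutions, write its difference from $\bar U$ as $(q',v,s)$ and set $\mathcal E=q'^2+c^{-2}|v|^2+s^2$. Since $D(c^{-2})=(\gamma-1)c^{-2}\operatorname{div}u$, system (2) gives
$$\partial_t\mathcal E+\operatorname{div}(\mathcal Eu+2q'v)\le C\mathcal E,\qquad |2q'v|\le c\,\mathcal E. \tag{9}$$
By (8), $|u|+c\le2\lambda$. Integrating (9) over cones shows that if $\mathcal E$ vanishes on $B_{j+1}$ at some time, then it vanishes on $B_j$ for a further time $\tau$.

At time $t_i+\tau$ we have $U=\bar U$ on $B_3$, and therefore $t_{i+1}\ge t_i+2\tau$. By (7), $U=\bar U$ on $B_2$ throughout $[t_i+\tau,t_{i+1}]$. Consequently $\tilde U_{i+1}=\bar U$ on $B_1$ throughout $[t_{i+1},t_{i+1}+\tau]$. Thus every free solution used after time $\tau$ equals $\bar U$ on $B_1$.

For $\sigma>0$ define
$$I_\sigma=\int_{\mathbb T^d}e^{-\sigma\varphi}\,\mathcal E\,dx .$$
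Outside $B_1$, (5) and (8) give $u\cdot\nabla\varphi-c|\nabla\varphi|\ge\lambda$. So (9) yields, for these free solutions,
$$\dot I_\sigma\le CI_\sigma-\sigma\int e^{-\sigma\varphi}\big(u\cdot\nabla\varphi-c|\nabla\varphi|\big)\mathcal E\,dx\le(C-\sigma\lambda)I_\sigma .$$
By (8), the cutoff in (6) multiplies $\mathcal E$ pointwise by at most $16$. The free solution in use at time $T_*$ therefore satisfies
$$\int\mathcal E(T_*)\,dx\le C'\exp\big(\sigma(\max\varphi-\min\varphi)-\sigma\lambda(T_*-\tau)\big)=C'e^{-\sigma},$$
where $C'$ does not depend on $\sigma$. Letting $\sigma\to\infty$ shows that it equals $\bar U$ at time $T_*$. Hence $U=\bar U$ from then on. ◁

Let $\mathcal R_\nu$ be the set of states that have an $H^k$ neighborhood all of whose points can be steered, in a common time, to one and the same element of $\mathcal F_\nu$. It has the following properties.

- **(R1)** $\mathcal R_\nu$ is open, is invariant under (3), and contains $\mathcal F_\nu$ by Theorem 2.
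- **(R2)** A smooth trajectory that ends in $\mathcal R_\nu$ starts in $\mathcal R_\nu$. This follows from part 2 of Theorem 1, keeping the control fixed.

### 4.2 Robustness of the Loading Phase

The following switching function allows us to replace the gas inside $B_1$.

**Lemma 1.** *Let $Y$ be a smooth vector field on $[0,T]\times\mathbb T^d$ all of whose integral curves meet $B_1$. There is a smooth function $\zeta$, equal to $1$ near $t=0$ and to $0$ near $t=T$, such that $(\partial_t+Y\cdot\nabla)\zeta$ vanishes outside $B_1$.*

**Proof of Lemma 1.** Solve $(\partial_t+Y\cdot\nabla)\eta=\chi_0$ with $\eta(0)=0$. Then $\eta_0=\min_x\eta(T,x)>0$, and we take $\zeta=1-\beta(\eta/\eta_0)$. ◁

By Kronecker's theorem and compactness, the lemma applies to any constant non-resonant $Y$ when $T$ is large. Fix such $T$ and $\zeta$ for $Y=\nu$, and let $S_*=2\ln c_*$. For $\Lambda\ge1$ set
$$\bar S=S_*+\Lambda\zeta,\qquad F=\Lambda(\partial_t+\nu\cdot\nabla)\zeta .$$
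Then $(0,\nu,\bar S)$ is an exact trajectory with control $(0,0,F)$. It ends at $(0,\nu,S_*)\in\mathcal F_\nu$.

Its initial Mach number is of order $e^{-\Lambda/2}$. The usual $H^\ell$ estimate involves $\exp\int\|\nabla c\|_\infty dt$, which is doubly exponential in $\Lambda$ and too large for our purpose. The next theorem gives a single exponential. Its proof adapts the commutator method of Métivier and Schochet [21].

**Theorem 3.** *There is $C_*>0$ such that, for all $\Lambda\ge1$, every smooth state with*
$$\|U_0-(0,\nu,S_*+\Lambda)\|_\ell\le e^{-C_*\Lambda}$$
*belongs to $\mathcal R_\nu$.*

**Proof of Theorem 3.** Apply the control $(0,0,F)$. Write $V=(q,v,s)=U-(0,\nu,\bar S)$, $W=(q,v)$ and $\kappa=c^2=e^{\bar S}e^{(\gamma-1)q+s}$. Then
$$Dq+\operatorname{div}v=0,\qquad Dv+\kappa\nabla q=0,\qquad Ds=-v\cdot\nabla\bar S, \tag{10}$$
$$D\kappa=\big(F-(\gamma-1)\operatorname{div}v\big)\kappa,\qquad [D,\partial_i]=-\partial_iv\cdot\nabla. \tag{11}$$
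Below, $C$ denotes constants independent of $\Lambda$, and $K$ denotes constants of the form $e^{C\Lambda}$. We work on a time interval $[0,t^*]\subset[0,T]$ on which $X:=\sup_t\|V(t)\|_\ell\le1$.

*Remainders.* Put $\mathcal O_0=0$. For $j\ge1$, let $\mathcal O_j$ denote any finite sum of terms of the following two types, written in components:

- (a) $a(t,x)\,\partial^\alpha W$ with $|\alpha|\le j-1$;
- (b) $a(t,x,V)\,\partial^{\alpha_1}V\cdots\partial^{\alpha_n}V$ with $n\ge2$, $\max_i|\alpha_i|\le j$ and $\sum_i|\alpha_i|\le j+1$.

All derivatives here are spatial. The coefficients $a$ are smooth, and each of their derivatives is bounded by some $K$ for bounded $V$.

Differentiation maps $\mathcal O_j$ into $\mathcal O_{j+1}$. Multiplication by $F$, $\kappa^{\pm1}$ or $e^{-S}$ preserves $\mathcal O_j$, because, for instance, $\kappa=e^{\bar S}+a(t,x,V)\cdot V$. For $j\le\ell$, at most one factor in (b) carries more than $(\ell+1)/2$ derivatives. Since $\ell\ge d+2$, the other factors are bounded by Sobolev embedding. Hence
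$$\|\mathcal O_j\|_0\le K\big(\|W\|_{j-1}+X^2\big),\qquad 1\le j\le\ell. \tag{12}$$

*Acoustic part.* Define $W_j=(q_j,v_j)$ by $W_0=W$ and
$$q_{j+1}=\operatorname{div}v_j,\qquad v_{j+1}=\kappa\nabla q_j .$$
Each term of $W_j$ carries at most $j$ derivatives of $V$ in total, and its linear terms involve only $W$. Thus $W_j$, and any product of $\nabla v$ with $\nabla W_j$ or $W_{j+1}$, is of type $\mathcal O_{j+1}$.

Let $a_j=\lfloor j/2\rfloor$ and $b_j=\lceil j/2\rceil$, so that $a_{j+1}=b_j$ and $b_{j+1}=a_j+1$. We claim that
$$Dq_j+\operatorname{div}v_j=a_jFq_j+\mathcal O_j,\qquad Dv_j+\kappa\nabla q_j=b_jFv_j+\mathcal O_j. \tag{13}$$
For $j=0$ this is (10). If (13) holds for $j$, then (11) gives
$$Dq_{j+1}=\operatorname{div}(Dv_j)+\mathcal O_{j+1}=-\operatorname{div}v_{j+1}+b_jFq_{j+1}+\mathcal O_{j+1},$$
$$Dv_{j+1}=Fv_{j+1}+\kappa\nabla(Dq_j)+\mathcal O_{j+1}=-\kappa\nabla q_{j+1}+(a_j+1)Fv_{j+1}+\mathcal O_{j+1}.$$
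This proves the claim. With $L(q,v)=(\operatorname{div}v,\nabla q)$, induction on $j$ also gives
$$W_j=\operatorname{diag}\big(e^{a_j\bar S},e^{b_j\bar S}I\big)L^jW+\mathcal O_j. \tag{14}$$

*Rotational part.* Let $\omega=\operatorname{curl}(e^{-S}v)$. We have
$$D(e^{-S}v)=-Fe^{-S}v-e^{(\gamma-1)q}\nabla q,$$
and the last term is a gradient. Hence $D\omega=-F\omega+\mathcal O_1$. Differentiating, we obtain for $|\alpha|=j-1$
$$D\partial^\alpha\omega=-F\partial^\alpha\omega+\mathcal O_j,\qquad \partial^\alpha\omega=e^{-\bar S}\partial^\alpha\operatorname{curl}v+\mathcal O_j. \tag{15}$$

*Energy estimate.* For $0\le j\le\ell$ set
$$E_j^2=\int\big(q_j^2+\kappa^{-1}|v_j|^2\big)dx+\sum_{|\alpha|=j-1}\|\partial^\alpha\omega\|_0^2 .$$
When we differentiate in time, the principal terms contribute $-2\int\operatorname{div}(q_jv_j)\,dx=0$. Moreover $|F|+|D\ln\kappa|+|\operatorname{div}u|\le C\Lambda$. So (12), (13) and (15) give
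$$\dot E_j\le C\Lambda E_j+K\big(\|W\|_{j-1}+X^2\big),\qquad E_j(0)\le K\|V(0)\|_\ell, \tag{16}$$
with the convention $\|W\|_{-1}=0$. The large constant $K$ multiplies only lower-order and quadratic terms.

By Fourier series, the derivatives of $W$ of order $j\ge1$ are controlled in $L^2$ by $L^jW$ and the derivatives of $\operatorname{curl}v$ of order $j-1$. Therefore (12), (14) and (15) imply
$$\|W\|_j\le K\big(E_j+\|W\|_{j-1}+X^2\big), \tag{17}$$
which also holds for $j=0$. Gronwall's lemma applied to (16) costs a factor $e^{C\Lambda T}$, which is another $K$. Using (16) and (17) for $j=0,\dots,\ell$ in turn, we get
$$\sup_t\|W\|_\ell\le K\big(\|V(0)\|_\ell+X^2\big).$$
The transport estimate for the last equation of (10) gives $\sup_t\|s\|_\ell\le C(\|s(0)\|_\ell+\Lambda\sup_t\|W\|_\ell)$. Altogether,
$$X\le K_0\big(\|V(0)\|_\ell+X^2\big),\qquad K_0=e^{C_0\Lambda}\ge1 .$$

If $\|V(0)\|_\ell\le1/(8K_0^2)$, continuity in $t^*$ and Theorem 1 show that the solution exists on $[0,T]$, with $X\le2K_0\|V(0)\|_\ell$. Since $\Lambda\ge1$, a large enough $C_*$ ensures this smallness and places $U(T)$ in any prescribed neighborhood of $(0,\nu,S_*)$. We conclude by (R1) and (R2). ◁

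### 4.3 Exact Controllability Without a Geometric Condition

**Theorem 4.** *Let $d\ge2$, $\gamma>1$, $k>d/2+1$, and let $O\subset\mathbb T^d$ be any nonempty open set. Let $\bar U_0,\bar U_1$ be constant states, each of which is subsonic or has a non-resonant velocity. There are $r,T_0>0$ such that, whenever*
$$T\ge T_0,\qquad\|U_0-\bar U_0\|_k<r,\qquad\|U_1-\bar U_1\|_k<r,$$
*there is a trajectory of (2), with control supported in $O$, such that $U(0)=U_0$ and $U(T)=U_1$.*

The remaining phases of the control keep $S$ constant. With $\mu=(\gamma-1)/2$ and $y=c/\mu$, the equations for $Z=(y,u)$ become
$$Dy+\mu y\operatorname{div}u=g_1,\qquad Du+\mu y\nabla y=g_2. \tag{18}$$
A smooth solution of (18) with $y>0$ and $g=(g_1,g_2)$ supported in $\overline{B_1}$ gives a smooth trajectory of (2).

We need two lemmas, which are proved in the Appendix. The first is the uniform estimate of Klainerman and Majda [17] in the form we require. The second is the flushing lemma of the return method [4,6,11].

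**Lemma 2.** *For each $M$ there is $C_M$ with the following property. Let $Z_a$ be a smooth solution of (18) on $[0,T]$ with right-hand side $g+\varrho$, where $g$ is smooth. Assume*
$$\int_0^T\|\nabla Z_a\|_\ell\,dt\le M,\qquad \eta:=\int_0^T\|\varrho\|_\ell\,dt\le\frac1{C_MT}.$$
*Then the solution $Z$ with right-hand side $g$ and $Z(0)=Z_a(0)$ is smooth on $[0,T]$, and $\|Z-Z_a\|_\ell\le C_M\eta$ there.*

**Lemma 3.** *There are $T>0$ and $\theta\in C_c^\infty((0,T)\times\mathbb T^d)$ such that $\Delta\theta=0$ outside $B_1$ and every integral curve of $\nabla\theta$ on $[0,T]$ meets $B_1$.*

**Proof of Theorem 4.** Let $\nu$ be any non-resonant unit vector. Steps 1–3 show that every constant state allowed in the theorem belongs to $\mathcal R_\nu$.

*Step 1: small Mach number.* Fix $w\in\mathbb R^d$ and an integer $J\ge1$. Take $T,\theta$ from Lemma 3, and $\zeta$ from Lemma 1 with $Y=\nabla\theta$. We look for an approximate solution of (18) of the form
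$$y=\frac1{\mu\varepsilon}+\varepsilon h,\qquad h=\sum_{j=0}^J\varepsilon^{2j}h_j,\qquad u=\sum_{j=0}^J\varepsilon^{2j}u_j .$$
Outside $B_1$, the equations to be satisfied are
$$\operatorname{div}u+\varepsilon^2(Dh+\mu h\operatorname{div}u)=0,\qquad Du+\nabla h+\mu\varepsilon^2h\nabla h=0. \tag{19}$$
Near $t=0$ and $t=T$ we require all $h_j$ and $u_j$ to vanish, except that $u_1=w$ near $t=0$ and $u_1=\nu$ near $t=T$.

At order zero take $u_0=\nabla\theta$ and $h_0=-\partial_t\theta-\frac12|\nabla\theta|^2$. At order $\varepsilon^{2j}$, $j\ge1$, system (19) reads
$$\operatorname{div}u_j=P_j,\qquad \partial_tu_j+u_0\cdot\nabla u_j+(\nabla^2\theta)u_j+\nabla h_j=Q_j. \tag{20}$$
Here $P_j$ and $Q_j$ are smooth and depend only on lower or earlier orders $0,\dots,j-1$. Each of their terms contains a derivative, so they vanish near $t=0$ and $t=T$.

Let $m^-$ and $m^+$ solve, along characteristics,
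$$\partial_tm+u_0\cdot\nabla m+(\nabla^2\theta)m=Q_j,$$
with $m^-(0)$ and $m^+(T)$ equal to the required initial and final values of $u_j$. Then $m=\zeta m^-+(1-\zeta)m^+$ solves the same equation outside $B_1$, and it takes the required constant values near both ends. Let $\phi$ be the zero-mean solution of
$$\Delta\phi=P_j-\operatorname{div}m-\chi_0\int P_j\,dx .$$
It vanishes near both ends. The functions
$$u_j=m+\nabla\phi,\qquad h_j=-\partial_t\phi-u_0\cdot\nabla\phi$$
solve (20) outside $B_1$ and meet the end conditions.

The resulting $Z_a$ solves (18) with right-hand side $g+\varrho$, where $g$ is supported in $\overline{B_1}$ and $\|\varrho\|_\ell\le C_J\varepsilon^{2J+1}$. Also $\|\nabla Z_a\|_\ell\le C_J$. For small $\varepsilon$, Lemma 2 gives an exact solution with $y>0$. It starts at $(c,u)=(\varepsilon^{-1},\varepsilon^2w)$ and ends within $C_J\varepsilon^{2J+1}$ of $(\varepsilon^{-1},\varepsilon^2\nu)$ in $H^\ell$.

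Choose $S=2\ln(1/\varepsilon)$, so that $q=\mu^{-1}\ln(\varepsilon c)$, and apply (3) with $\alpha=0$ and $\lambda=\varepsilon^{-2}$. We obtain a smooth trajectory that starts at $(0,w,6\ln(1/\varepsilon))$ and ends within $C_J\varepsilon^{2J-1}$ of $(0,\nu,6\ln(1/\varepsilon))$.

For $\Lambda=6\ln(1/\varepsilon)-S_*$, the radius in Theorem 3 is $e^{C_*S_*}\varepsilon^{6C_*}$. The constant $C_*$ does not depend on $J$. Choose $J$ with $2J-1>6C_*$. For all small $\varepsilon$ the end point then lies in $\mathcal R_\nu$. By (R1) and (R2), every constant state with velocity $w$ and sufficiently large sound speed lies in $\mathcal R_\nu$.

*Step 2: subsonic states.* Consider a constant state with velocity $w$ and sound speed $c_0>|w|$. Take $c_1>c_0$ large enough for Step 1 to apply. We compress the gas quasi-statically, in the spirit of [8].

Let $t'=\delta t\in[0,1]$ and $\hat c(t')=c_0+(c_1-c_0)\beta(t')$. Set
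$$y=\hat c/\mu+\delta y_1+\delta^2y_2,\qquad u=w+\nabla\phi,\qquad \phi=\delta\phi_1+\delta^2\phi_2,$$
where $y_j,\phi_j$ are functions of $(t',x)$. The left side of the second equation in (18) is the gradient of $\partial_t\phi+\frac12|u|^2+\frac\mu2y^2$. So (18) holds outside $B_1$ up to order $\delta^2$ if, for $j=1,2$,
$$w\cdot\nabla y_j+\hat c\,\Delta\phi_j=P_j-\chi_0\int P_j\,dx,\qquad w\cdot\nabla\phi_j+\hat c\,y_j=Q_j .$$
Now $P_1=-\hat c'/\mu$, $Q_1=0$, and
$$P_2=-\partial_{t'}y_1-\nabla\phi_1\cdot\nabla y_1-\mu y_1\Delta\phi_1,\qquad Q_2=-\partial_{t'}\phi_1-\tfrac12|\nabla\phi_1|^2-\tfrac\mu2y_1^2 .$$
Eliminating $y_j$ gives
$$\big(\hat c^2\Delta-(w\cdot\nabla)^2\big)\phi_j=\hat c\Big(P_j-\chi_0\int P_j\,dx\Big)-w\cdot\nabla Q_j .$$
The operator is elliptic because $\hat c>|w|$, and the right side has zero mean. The zero-mean solution is smooth in $(t',x)$ and vanishes near $t'=0$ and $t'=1$, as does $y_j$.

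This approximate solution has $\|\nabla Z_a\|_\ell=O(\delta)$ and $\|\varrho\|_\ell=O(\delta^3)$ on an interval of length $1/\delta$. Lemma 2 applies for small $\delta$, with $\eta=O(\delta^2)$. The exact trajectory ends within $O(\delta^2)$ of a fixed constant state with velocity $w$ and sound speed $c_1$. That state lies in the open set $\mathcal R_\nu$, so the initial state lies in $\mathcal R_\nu$ by (R2).

*Step 3: non-resonant states.* Let $(\bar q,w,S_0)$ be constant with $w$ non-resonant, and take $\zeta$ from Lemma 1 with $Y=w$. Then $(\bar q,w,S_0+\Lambda(1-\zeta))$ is a smooth trajectory. For large $\Lambda$ it ends at a subsonic constant state. By Step 2 and (R2), it starts in $\mathcal R_\nu$.

*Step 4: conclusion.* Apply Theorem 2 to $\nu$ and to $-\nu$, and use (4). Each $\bar U\in\mathcal F_\nu$ can then be steered to, and reached from, every nearby state. Mutual reachability is therefore an equivalence relation on $\mathcal F_\nu$ with open classes. Since $\mathcal F_\nu$ is connected, there is only one class.

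Because $\bar U_0\in\mathcal R_\nu$, all states $U_0$ near $\bar U_0$ can be steered in a common time to one state $U'\in\mathcal F_\nu$. Because $\bar U_1^\dagger\in\mathcal R_{-\nu}$, (4) provides a state $U''\in\mathcal F_\nu$ that can be steered in a common time to all states $U_1$ near $\bar U_1$. Hence
$$U_0\to U'\to U''\to U_1$$
in a time $T_0$ independent of $U_0$ and $U_1$. Any $T\ge T_0$ is obtained by waiting at the steady state $U'$. ◁

**Remark 1.** The control depends on $U_0$ only through the event-triggered phase (6), (7), and on $U_1$ only through its time reversal. The other phases use controls that are fixed in advance.

## 5. Consequences and Limitations

### 5.1 Boundary Control

As in [4,11], a boundary control is specified by a solution in the domain, and the control is its trace on the boundary.

**Corollary 5.** *Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain and let $\bar U_0,\bar U_1$ be any two constant states. There are $r,T>0$ such that any $U_0,U_1$ with $\|U_i-\bar U_i\|_{H^k(\Omega)}<r$ are joined by a solution $U\in C([0,T];H^k(\Omega))$ of (1). The same holds when $\Omega$ is $\mathbb T^d$ minus an arbitrarily small closed ball, for constant states as in Theorem 4.*

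**Proof of Corollary 5.** In the first case, almost every rotation makes each of the two velocities zero or non-resonant. After such a rotation and a dilation of $(t,x)$, the set $\overline\Omega$ lies inside a period cell. In both cases, extend $U_i-\bar U_i$ to the torus by a bounded extension operator. Apply Theorem 4 with $O=\mathbb T^d\setminus\overline\Omega$, and restrict the trajectory to $\Omega$. ◁

### 5.2 Role of the Nonlinearity

Suppose that $\overline O\ne\mathbb T^d$. In the linearization of (2) at rest, the entropy perturbation is constant in time outside $O$. If $O$ is a small ball, there are also straight sound rays that never meet it. Theorem 4 therefore cannot be obtained by linearizing at the given constant states.

Some restriction on the initial data is unavoidable for classical solutions. Take a plane isentropic simple wave of fixed amplitude that breaks at a point outside $\overline O$. If it is steep enough, it breaks before any signal from $O$ can arrive. By finite propagation speed, no control prevents this.

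## 6. Concluding Remarks

The full compressible Euler equations on the torus are exactly controllable near all subsonic and almost all supersonic constant states, from any open set and in every dimension $d\ge2$. The proof gives no useful values for $r$ and $T_0$, and its trajectories pass far from the initial state.

Three cases are not covered: sonic or supersonic states on the torus with a resonant velocity, domains with uncontrolled rigid walls, and barotropic models such as the shallow water equations. In the last case there is no entropy variable with which to lower the sound speed at constant pressure.

## Appendix

### A. Proof of Lemma 2

System (18) has the form $\partial_tZ+\sum_lA_l(Z)\partial_lZ=g$, where the matrices $A_l(Z)$ are symmetric and linear in $Z$. The local theory quoted in Theorem 1 applies to it. The difference $V=Z-Z_a$ satisfies
$$\partial_tV+\sum_lA_l(Z_a+V)\partial_lV+\sum_lA_l(V)\partial_lZ_a=-\varrho .$$
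In the $H^\ell$ energy estimate, both the integration by parts and the commutators involve only derivatives of $Z_a+V$. Hence
$$\frac d{dt}\|V\|_\ell\le C\big(\|\nabla Z_a\|_\ell+\|V\|_\ell\big)\|V\|_\ell+\|\varrho\|_\ell,$$
where $C$ depends only on $d$, $\ell$ and $\gamma$.

As long as $\|V\|_\ell\le1/T$, Gronwall's lemma gives $\|V\|_\ell\le e^{C(M+1)}\eta$. With $C_M=2e^{C(M+1)}$, this is at most $1/(2T)$. The bound, and with it the smooth solution, therefore persists on $[0,T]$. ◁

### B. Proof of Lemma 3

Let $\mathcal V$ be the vector space of fields $\nabla\vartheta$ with $\vartheta\in C^\infty(\mathbb T^d)$ and $\operatorname{supp}\Delta\vartheta\subset B_1$. We first show that the values of these fields at any point $x$ span $\mathbb R^d$.

Suppose that $\xi$ is orthogonal to all of these values, and let $G$ be the Green function of the torus. Taking $\vartheta=G*f$ gives
$$\int\xi\cdot\nabla G(x-x')f(x')\,dx'=0$$
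for all $f\in C_c^\infty(B_1\setminus\{x\})$ of zero mean. So the function $x'\mapsto\xi\cdot\nabla G(x-x')$ is constant on an open set. It is harmonic on the connected set $\mathbb T^d\setminus\{x\}$, hence constant there. It is unbounded near $x$ unless $\xi=0$, so $\xi=0$.

By the inverse function theorem, the group generated by the flows of $\mathcal V$ has open orbits. It therefore acts transitively on $\mathbb T^d$. By compactness, it contains $\Phi_1,\dots,\Phi_n$ such that every point is sent into $B_1$ by at least one $\Phi_m$.

Write the maps $\Phi_1,\Phi_1^{-1},\dots,\Phi_n,\Phi_n^{-1}$, in this order, as successive time-one flows of fields $\nabla\vartheta_0,\dots,\nabla\vartheta_{N-1}\in\mathcal V$. Set $T=N$ and
$$\theta(t,x)=\sum_{i=0}^{N-1}\beta'(t-i)\,\vartheta_i(x).$$
The flow of $\nabla\theta$ equals each $\Phi_m$ at some integer time. Every integral curve therefore meets $B_1$. ◁
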